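# The Sarnak–Xue conjecture for principal congruence subgroups of SL(n, ℤ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Sarnak–Xue multiplicity conjecture for the principal congruence subgroups of $\mathrm{SL}_n(\mathbb Z)$, for every $n\ge3$, every level and every irreducible unitary representation of $\mathrm{SL}_n(\mathbb R)$. The result transfers to cocompact lattices from division algebras. We also prove a density theorem at finite places that is uniform in the level and the infinitesimal character. For $n\ge5$ it improves the level exponent of Assing, Blomer and Nelson.

## 1. Introduction

Let $\Gamma(q)\subset\mathrm{SL}_n(\mathbb Z)$ be the principal congruence subgroup. Its index is $\asymp q^{n^2-1}$. For an irreducible unitary representation $\tau$ of $\mathrm{SL}_n(\mathbb R)$, let $m(\tau,\Gamma)$ be its multiplicity in the discrete spectrum of $L^2(\Gamma\backslash\mathrm{SL}_n(\mathbb R))$. Let $\mathsf p(\tau)$ be the infimum of the $r\ge2$ for which its $K$-finite matrix coefficients lie in $L^r$.

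Sarnak and Xue [SX, Sa] conjectured that multiplicities in congruence covers are bounded by the index to the power $2/\mathsf p(\tau)+\varepsilon$.

**Theorem 1.** *Let $n\ge3$ and let $\tau$ be any irreducible unitary representation of $\mathrm{SL}_n(\mathbb R)$.*

*(a) For all $q\ge1$,*
$$m(\tau,\Gamma(q))\ll_{\tau,\varepsilon}\big(q^{n^2-1}\big)^{2/\mathsf p(\tau)+\varepsilon}.$$

*(b) Let $\mathcal O$ be a maximal order in a central division algebra of degree $n$ over $\mathbb Q$ that splits over $\mathbb R$. For $q$ prime to the discriminant, the same bound holds for the cocompact lattices $\Gamma_{\mathcal O}(q)=\mathcal O^1\cap(1+q\mathcal O)$, with a constant depending also on $\mathcal O$.*

An irreducible unitary representation $\Pi$ of $\mathrm{GL}_n(\mathbb Q_v)$ is the Langlands quotient of a representation induced from $\bigotimes_i\xi_i|\det|^{c_i}$, where the $\xi_i$ are unitary discrete series and the $c_i$ are real. List each $c_i$ as often as the size of its block. This gives the *exponents* $\sigma_1\ge\dots\ge\sigma_n$, which satisfy $\sigma_i=-\sigma_{n+1-i}$. Put
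$$s_k=\sigma_1+\dots+\sigma_k,\qquad \theta(\Pi)=\max_{0<k<n}\frac{2s_k}{k(n-k)}.$$
The matrix coefficients of $\Pi$ are dominated by the spherical function with parameter $(\sigma_i)$, hence by $\Xi^{1-\theta}$, where $\Xi$ is Harish-Chandra's function. Therefore
$$2/\mathsf p(\Pi)\ge1-\theta(\Pi).\tag{1.1}$$

Put $N=n(n-1)/2$ and $d=d_n=n(n+1)/2-1$, so that $d+N=n^2-1$. Let $K(q)\subset\mathrm{GL}_n(\widehat{\mathbb Z})$ be the principal congruence subgroup. For $T\ge1$, let $\mathcal F(q,T)$ be the set of cuspidal representations of $\mathrm{GL}_n(\mathbb A)$ with central character trivial on $\mathbb R_{>0}$, a nonzero $K(q)$-fixed vector, and infinitesimal character of norm at most $T$. They need not be spherical at infinity. Write $Q=qT$. The expected size of this family is $qQ^d$.

**Theorem 2.** *Let $n\ge3$. If $(m,q)=1$ and $m\le Q^{2n-2}$, the Hecke eigenvalues satisfy*
$$\sum_{\pi\in\mathcal F(q,T)}|\lambda_\pi(m)|^2\ll_\varepsilon qQ^{d+\varepsilon}.\tag{1.2}$$
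*For a prime $p\nmid q$ and $\sigma,\theta\ge0$,*
$$\#\{\pi\in\mathcal F(q,T):\sigma_1(\pi_p)\ge\sigma\}\ll_{p,\varepsilon}qQ^{d-4(n-1)\sigma+\varepsilon},\tag{1.3}$$
$$\#\{\pi\in\mathcal F(q,T):\theta(\pi_p)\ge\theta\}\ll_{p,\varepsilon}qQ^{d-(n^2-1)\theta+\varepsilon}.\tag{1.4}$$

### Previous results

For $n=2$ the conjecture is due to Huxley [Hu] and Sarnak–Xue [SX]. In higher rank, Blomer [Bl] proved a density theorem for $\Gamma_0(q)$ with $q$ prime, and Assing–Blomer [AB] treated $\Gamma(q)$ with $q$ squarefree.

For arbitrary $q$, Assing–Blomer–Nelson [ABN] count *spherical* cusp forms for $\Gamma(q)$ with parameter at most $T$ and with $\sigma_1\ge\sigma$ at a given unramified place. Their bound is
$$T^{O(1)}q^{n^2-1-2(n+2)\sigma+\varepsilon},\tag{1.5}$$
which they improve to $T^{O(1)}q^{8-12\sigma+\varepsilon}$ for $n=3$.

Assing–Jana [AJ] proved Sarnak's density hypothesis at finite places in the $T$-aspect at level one. We claim no novelty for the case $q=1$ of (1.2) and (1.3). The bounds of Lichtman–Pascadi [LP] are stronger for $\sigma$ near $1/2$, but give nothing for small $\sigma$. For cocompact lattices, Golubev–Kamber [GK] and Lutsko [Lu] prove implications between density hypotheses and lattice point counts.

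### What is new

Three problems posed in [ABN, §1.5] are to use Sarnak's invariant $\mathsf p$ in place of $\sigma_1$, to allow non-spherical representations, and to obtain a hybrid bound in $q$ and $T$. Theorem 1 settles the first two in the setting of the Sarnak–Xue conjecture, where $\tau$ is fixed. Theorem 2 settles all three at finite places.

For $n\ge4$, Theorem 1 is new even for spherical $\tau$. For example, for even $n$ and exponents $(\sigma,\dots,\sigma,-\sigma,\dots,-\sigma)$, the conjecture requires a saving of $q^{(4n-4/n)\sigma}$. The bound (1.5) saves only $q^{(2n+4)\sigma}$.

Passing from representations to forms for $\Gamma(q)$ costs a factor $q^{N-1+\varepsilon}$, by Lemma 9 and (7.1). So at finite places (1.3) replaces $2(n+2)$ in (1.5) by $4(n-1)$, which is larger for all $n\ge5$.

### Method

Our construction resembles the one behind Buttcane's arithmetic Kuznetsov formula [Bu, §§4.2, 8], which goes back to Cogdell and Piatetski-Shapiro [CPS]. The seed of a Poincaré series is prescribed directly on the group, with compact support modulo the unipotent subgroup in a translate of the open Bruhat cell. Its support then decides which Kloosterman terms occur. The price is that every $K$-type appears on the spectral side. For our problem this is an advantage, and we only need lower bounds for the spectral weights.

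We shrink the support and translate the seed along each fundamental coweight. Minors and the product formula then eliminate all Kloosterman terms except two one-parameter families, which we estimate directly.

The use of Kuznetsov-type formulas for density theorems, the diagonal matrix $D$ below, and the special role of one Weyl element come from [Bl, AB, ABN].

## 2. Notation

Implied constants may depend on $n$ and $\varepsilon$. We allow $n=2$ except where stated.

Let $G=\mathrm{GL}_n$, let $U$ be its upper triangular unipotent subgroup, and put $[U]=U(\mathbb Q)\backslash U(\mathbb A)$. Embed $H=\mathrm{GL}_{n-1}$ in the upper left corner and put $U_H=U\cap H$. For diagonal $a$, put $\delta(a)=\prod_{i<j}|a_i/a_j|$. Unipotent groups carry the standard measures in their matrix entries, and the groups $\mathrm{GL}_j(\mathbb Z_p)$ have volume one.

Let $\psi$ be the standard character of $\mathbb A/\mathbb Q$, extended to $U(\mathbb A)$ by $\psi(u)=\psi(\sum u_{i,i+1})$. Let $y$ be the idele with $y_\infty=T$, with $y_p=q^{-1}$ for $p\mid q$, and with $y_p=1$ otherwise. Thus $|y|=Q$. Put
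$$D=\operatorname{diag}(y^{n-1},\dots,y,1),\qquad\psi'(u)=\psi(DuD^{-1}).$$
For a local Whittaker function, write $\|W\|^2=\int_{U_H\backslash H}|W|^2$.

For a small constant $\eta=\eta(n)>0$, put
$$B_\infty=\{g\in\mathrm{SL}_n(\mathbb R):\|g-1\|<\eta/T\},\qquad B=B_\infty\times K(q),\qquad\Omega=BB^{-1}.$$
Set $h_\infty=1/T$ and $h_p=|q|_p$, so that $\prod_vh_v=1/Q$.

Minors formed from the last $j$ rows of a matrix are left $U$-invariant. Among them, the minor $\Delta_j$ that uses the first $j$ columns is also right $U$-invariant. For $\eta$ small, every $g\in\Omega_v$ has the following properties.

- **(M1)** Each minor of $g$ is within $h_v$ of the corresponding minor of the identity.
- **(M2)** We have $|\Delta_j(g)|_v\le h_v^{\min(j,n-j)}$ for $0<j<n$, and $|\Delta_{n-1}(g-1)|_v\le h_v^{n-1}$. These inequalities are strict for $v=\infty$.

The first bound in (M2) holds because $\min(j,n-j)$ columns of that minor contain no diagonal entry of $g$.

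For $1\le k\le n/2$ define
$$\beta_k=\begin{cases}2n-2,&k=1,\\4,&(n,k)=(4,2),\\n+1-k,&\text{otherwise.}\end{cases}$$

**Lemma 3.** *Let $n\ge3$ and $\theta=\theta(\Pi)$. There is $k\le n/2$ such that $\sigma_k-\sigma_{k+1}\ge\theta$ and $2\beta_ks_k\ge(n^2-1)\theta$.*

*Proof.* Since $s_k=s_{n-k}$, the maximum defining $\theta$ is attained at some $k\le n/2$. We have $s_j\le\theta j(n-j)/2$ for $0\le j\le n$, with equality at $j=k$. Hence
$$\sigma_k-\sigma_{k+1}=2s_k-s_{k-1}-s_{k+1}\ge\theta.$$

It remains to check that $\beta_kk(n-k)\ge n^2-1$. The left side equals:

- $2(n-1)^2$ for $k=1$, $n\ge3$;
- $16$ for $k=2$, $n=4$;
- $2(n-1)(n-2)$ for $k=2$, $n\ge5$;
- $3(n-2)(n-3)$ for $k=3$, $n\ge6$.

Each is at least $n^2-1$. For $k\ge4$ the left side is at least $4(n/2)^2$. ∎

## 3. The norm of a Poincaré series

Fix $k\le n/2$ and an idele $x$ with $|x|=1/M$. Put
$$t=\operatorname{diag}(xI_k,I_{n-k}),\qquad a=tD.$$
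We multiply $a$ by a positive real scalar so that it lies in $G(\mathbb A)^1$. This scalar plays no further role.

For bounded measurable $f$ supported in $B$, define
$$P(g)=\int_{[U]}\sum_{\gamma\in G(\mathbb Q)}\overline{f(a^{-1}u^{-1}\gamma g)}\,\psi(u)\,du.$$
This is a bounded, compactly supported function on $G(\mathbb Q)\backslash G(\mathbb A)^1$. For a cusp form $\phi$ with $\psi$-Whittaker function $W_\phi$, unfolding gives
$$\langle\phi,P\rangle=\int f(g)W_\phi(ag)\,dg.\tag{3.1}$$

**Proposition 4.** *If $1\le M\le Q^{\beta_k}$, then $\|P\|^2\ll\delta(a)Q^{-N}\|f\|_2^2$.*

*Proof.* Put $\mathcal K(z)=\int f(g)\overline{f(z^{-1}g)}\,dg$. This function is supported in $\Omega$ and bounded by $\|f\|_2^2$. Unfolding gives
$$\|P\|^2=\int_{[U]^2}\sum_{\gamma\in G(\mathbb Q)}\mathcal K(a^{-1}u^{-1}\gamma u'a)\,\overline{\psi(u)}\psi(u')\,du\,du'.$$

Split the sum into $U(\mathbb Q)$-double cosets, represented by monomial matrices $\gamma$. The term of $\gamma$ contains as a factor the integral of the character $\psi(u)\overline{\psi(\gamma u\gamma^{-1})}$ over $[U\cap\gamma^{-1}U\gamma]$. As usual, this vanishes unless $\gamma$ is block antidiagonal with scalar blocks. We consider only such $\gamma$.

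Put $\gamma'=a^{-1}\gamma a$ and $U_\gamma=U\cap\gamma^{-1}\,{}^tU\gamma$. Let $\delta_\gamma(a)$ be the modulus of conjugation by $a$ on $U_\gamma(\mathbb A)$. Unfold the term of $\gamma$ to $U(\mathbb A)\times U_\gamma(\mathbb A)$ and conjugate both variables by $a$. For any $g$,
$$\operatorname{vol}\{u\in U(\mathbb A):ug\in\Omega\}\le\operatorname{vol}(U(\mathbb A)\cap\Omega\Omega^{-1})\ll Q^{-N}.$$
So the term of $\gamma$ is $\ll\delta(a)Q^{-N}\|f\|_2^2\,J(\gamma)$, where
$$J(\gamma)=\delta_\gamma(a)\operatorname{vol}\{u\in U_\gamma(\mathbb A):\gamma'u\in U(\mathbb A)\Omega\}.$$

We must show that $\sum_\gamma J(\gamma)\ll1$. Suppose $J(\gamma)\ne0$. Then $\gamma'\in U(\mathbb A)\Omega U(\mathbb A)$, and in particular $\det\gamma=1$. The only scalar that occurs is $\gamma=1$, with $J(1)=1$.

**Step 1: the possible blocks.** A non-scalar $\gamma$ has $\Delta_j(\gamma)\in\mathbb Q^\times$ at each block boundary $0<j<n$. Put $\kappa=\min(j,n-j)$. By the product formula,
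$$|\Delta_j(\gamma')|=\prod_{i\le\kappa}|a_i/a_{n+1-i}|=Q^{\kappa(n-\kappa)}M^{-\min(k,\kappa)}.$$
By (M2) this is less than $Q^{-\kappa}$. Hence
$$M^{\min(k,\kappa)}>Q^{\kappa(n+1-\kappa)}.\tag{3.2}$$

The function $\kappa(n+1-\kappa)$ increases for $\kappa\le n/2$. So (3.2) is impossible if $M\le Q^{n+1-k}$, whether $\kappa\le k$ or $\kappa\ge k$. This proves the proposition except in two cases:

- **(A)** $k=1$ and $n\ge3$. Here (3.2) forces $j\in\{1,n-1\}$.
- **(B)** $k=2$ and $n=4$. Here (3.2) forces $j=2$.

**Step 2: reduction to one parameter in case (A).** Suppose first that $1$ is a block boundary. Deleting the first row and last column of $\gamma'$ leaves
$$\begin{pmatrix}0&R\\c'&0\end{pmatrix},\qquad c'=c\,a_1/a_n,\quad c\in\mathbb Q^\times.$$
Here $R$ is upper triangular of size $n-2$, with constant diagonal $r\in\mathbb Q$. If $n-1$ is not a block boundary, then $r=0$.

For $g\in U\gamma'U$, the corresponding submatrix has the form
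$$\begin{pmatrix}c'\mathbf v&R'+c'\mathbf v\mathbf w\\c'&c'\mathbf w\end{pmatrix},$$
where $\mathbf v$ is a column, $\mathbf w$ is a row, and $R'$ is again upper triangular with diagonal $r$. Replacing $g$ by $g-1$ replaces $R'$ by $R'-1$. Therefore
$$\Delta_{n-1}(g-1)=\pm c'(r-1)^{n-2}.$$

If $r\ne1$, then (M2) and the product formula give $Q^{n-1}/M=|c'|<Q^{-(n-1)}$. This contradicts $M\le Q^{2n-2}$. So $r=1$.

In particular, $1$ cannot be the only block boundary. Since $\Omega=\Omega^{-1}$, applying this to $\gamma^{-1}$ shows that $n-1$ cannot be the only one either. Thus the matrices that remain in cases (A) and (B) are, respectively,
$$\gamma'=\begin{pmatrix}0&0&-1/c'\\0&I_{n-2}&0\\c'&0&0\end{pmatrix},\qquad\gamma'=\begin{pmatrix}0&\pm I_2/c'\\c'I_2&0\end{pmatrix}.$$
In case (B), $c'=c\,a_1/a_3=c\,a_2/a_4$ with $c\in\mathbb Q^\times$, and $|c'|=Q^2/M$.

**Step 3: local volumes.** Put $\Lambda_v=h_v/|c'|_v$. By (M1), $\Lambda_v\ge1$. Set $L_\infty=1+\log\Lambda_\infty$ and $L_p=1+\log_p\Lambda_p$. For $S>0$ and $z_0\in\mathbb Q_v$,
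$$\operatorname{vol}\{(b,b'):|b|_v\le\Lambda_v,\ |b'|_v\le S,\ |bb'-z_0|_v\le S\}\ll\int_{|b|_v\le\Lambda_v}\frac{S\,db}{\max(1,|b|_v)}\ll SL_v.\tag{3.3}$$
In (3.3) and in the rest of this step, local implied constants equal $1$ at finite places.

In case (A), $\delta_\gamma(a)=|c'|^{n-1}$, and
$$u=\begin{pmatrix}1&\mathbf b&z\\0&I&\mathbf b'\\0&0&1\end{pmatrix},\qquad\gamma'u=\begin{pmatrix}0&0&-1/c'\\0&I&\mathbf b'\\c'&c'\mathbf b&c'z\end{pmatrix}.$$
Index $\mathbf b$ and $\mathbf b'$ by $2,\dots,n-1$. If $\gamma'u\in U(\mathbb Q_v)\Omega_v$, then (M1) applies to all minors formed from its bottom rows.

- The last row gives $|b_j|_v\le\Lambda_v$ and $|z-1/c'|_v\le\Lambda_v$.
- The last $n-1$ rows, with column $j$ omitted, give $|b_j'|_v\le\Lambda_v$.
- The minor on rows and columns $j,\dots,n$ is $c'(z-\sum_{i\ge j}b_ib_i')$, and it lies within $h_v$ of $1$. Subtracting consecutive such minors gives $|b_jb_j'|_v\ll\Lambda_v$.

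By (3.3), the local volume is $\ll\Lambda_v^{n-1}L_v^{n-2}$.

In case (B), $\delta_\gamma(a)=|c'|^4$ and $u=\begin{pmatrix}I&X\\0&I\end{pmatrix}$.

- The last row gives $|X_{21}|_v\le\Lambda_v$ and $|X_{22}-1/c'|_v\le\Lambda_v$.
- The minor on rows and columns $2,3,4$ is $\pm c'X_{11}$. So $X_{11}$ lies in a ball of radius $\Lambda_v$.
- The last two rows give $|X_{12}|_v\le\Lambda_v/|c'|_v$ and $|\det X-c'^{-2}|_v\le\Lambda_v/|c'|_v$.

Apply (3.3) to $(X_{21},X_{12})$. The local volume is $\ll\Lambda_v^3|c'|_v^{-1}L_v$.

In both cases we obtain
$$J(\gamma)\ll Q^{-(n-1)}\prod_vL_v^{n-2}.\tag{3.4}$$

**Step 4: the sum over $c$.** The number $C=\prod_v\Lambda_v=(Q|c'|)^{-1}$ does not depend on $c$. It equals $M/Q^n$ in case (A) and $M/Q^3$ in case (B). In both cases $C\le Q^{n-2}$.

Choose $c_0\in\mathbb Q^\times$ for which every $\Lambda_p$ equals $1$. The conditions $\Lambda_v\ge1$ say that $c=c_0l$ with $l\in\mathbb Z$ and $0<|l|\le C$. Then $\prod_pL_p$ is the number of positive divisors of $l$, and $L_\infty\le1+\log C$. So the sum of (3.4) over $c$ is $\ll C^{1+\varepsilon}Q^{-(n-1)}\ll1$. ∎

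## 4. Three Whittaker functions

In this section, Whittaker models are taken with respect to the local components of $\psi'$.

### 4.1. Large infinitesimal character

Let $\Pi$ be a generic irreducible unitary representation of $G(\mathbb R)$. We use two facts about its smooth Whittaker model. The norm $\|W\|$ is finite and $G(\mathbb R)$-invariant [JS, Bar]. Every smooth $\psi'$-equivariant function on $H(\mathbb R)$ with compact support modulo $U_H(\mathbb R)$ is the restriction of some $W$ [Ja, Proposition 5].

The next lemma is in the spirit of the microlocal results of [Ne, AJ]. We give a direct proof, using a filtration that goes back to [Ko].

**Lemma 5.** *If $\eta$ is small enough and $\Pi$ has infinitesimal character of norm at most $T$, there is $W$ with $\|W\|^2\ll T^{-N}$ and $|W-1|\le1/2$ on $B_\infty$.*

*Proof.* Let $\mathfrak l$ be the span of the matrix units $E_{ij}$ with $j\le i<n$. It has dimension $N$. We first show that, for every monomial $X$ in the $E_{ij}$ and every Whittaker function $V$ of $\Pi$,
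$$T^{-\deg X}|(XV)(1)|\ll_X\sum_YT^{-\deg Y}|(YV)(1)|.\tag{4.1}$$
Here $Y$ runs over a finite set of monomials in $\mathfrak l$ that depends only on $X$.

Give $E_{ij}$ the weight $1+i-j$, and filter the enveloping algebra by weight. Commutators lower the weight, so the associated graded algebra is commutative. Let $\mathcal I$ be the right ideal generated by the $E_{i,i+1}-2\pi\sqrt{-1}$ and the $E_{ij}$ with $j>i+1$. By the Poincaré–Birkhoff–Witt theorem, $\mathcal I$ contains every element of negative weight.

Modulo the symbols of these generators, the graded algebra is $\mathbb C[e_{ij}:i\ge j]$. This is the coordinate ring of the matrices $e$ with $2\pi\sqrt{-1}$ on the superdiagonal and zeros above it. For $1\le r\le n$, the central element
$$C_r=\sum E_{i_1i_2}E_{i_2i_3}\cdots E_{i_ri_1}$$
has weight $r$ and symbol
$$\operatorname{tr}(e^r)=r(2\pi\sqrt{-1})^{r-1}(e_{r,1}+\dots+e_{n,n+1-r})+(\text{a polynomial in variables of weight}<r).$$
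We can solve successively for the variables in the last row. So the coordinate ring is generated by these traces and the $e_{ij}$ with $j\le i<n$.

By induction on weight, $X$ is therefore congruent modulo $\mathcal I$ to a linear combination of products $CY$. Here $C$ is a monomial in the $C_r$, $Y$ is a monomial in $\mathfrak l$, and $\operatorname{wt}C+\operatorname{wt}Y\le\operatorname{wt}X$.

Now apply the automorphism $E_{ij}\mapsto T^{i-j}E_{ij}$. It fixes $C$, and it multiplies a monomial by $T^{\operatorname{wt}-\deg}$. It carries $\mathcal I$ into the annihilator of the functional $V\mapsto V(1)$. Since $C$ acts on $\Pi$ by a scalar $O(T^{\operatorname{wt}C})$, we obtain (4.1).

Fix $\Phi\in C_c^\infty(\mathfrak l)$ with $\Phi(0)=1$. Choose $W$ such that
$$W(u\exp A)=\psi'(u)\Phi(TA)\qquad(u\in U_H(\mathbb R),\ A\in\mathfrak l),$$
and such that $W$ vanishes on the rest of $H(\mathbb R)$.

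For $g\in H(\mathbb R)$, apply (4.1) to $V=\Pi(g)W$ and the monomials occurring in $\operatorname{Ad}(g)X$. The right side involves only left derivatives of $W|_H$ at $g$. Hence $(XW)|_H$ vanishes outside the support of $W|_H$. At the points $\exp A$ of that support, it is $O_X(T^{\deg X})$. The support has volume $O(T^{-N})$ in $U_H\backslash H$, so
$$\|XW\|\ll_XT^{\deg X-N/2}.\tag{4.2}$$

Sobolev's inequality on a ball of radius $1/T$ in $\exp\mathfrak l$ gives
$$|V(1)|\ll T^{N/2}\sum_{\deg Y\le N}T^{-\deg Y}\|YV\|.$$
Take $V=\Pi(g)E_{ij}W$, with $g$ in a fixed compact neighbourhood of $1$ in $G(\mathbb R)$. Invariance of the norm and (4.2) give $(E_{ij}W)(g)\ll T$. Since $W(1)=1$, the lemma follows. ∎

### 4.2. Non-tempered growth at infinity

For $Z\ge1$, put $t_Z=\operatorname{diag}(Z^{-1}I_k,I_{n-k})$. Here we again prescribe a function on an open Bruhat cell. This avoids any analysis of $K$-types.

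**Lemma 6.** *Fix $T$ and a generic irreducible unitary representation $\Pi$ of $G(\mathbb R)$ with $\sigma_k>\sigma_{k+1}$. There are finitely many $f_i\in C_c^\infty(B_\infty)$ and nonzero Whittaker functions $W_i$ such that, for all large $Z$,*
$$\max_i|(\Pi(f_i)W_i)(t_Z)|\gg_{\Pi,T}\delta(t_Z)^{1/2}Z^{s_k}.$$

*Proof.* Since $\Pi$ is generic, its standard module is irreducible [Vo]. We may therefore permute the inducing blocks. By the hypothesis and the symmetry of the exponents, the $k$ smallest exponents form a union of blocks.

Thus $\Pi$ is induced from a representation $\Pi_1\otimes\Pi_2$ of the Levi factor of the lower parabolic $P^-$ of type $(k,n-k)$. Both factors are generic, and the central character $\omega_1$ of $\Pi_1$ satisfies $|\omega_1|=|\cdot|^{-s_k}$.

Let $U_P\subset U$ be the opposite unipotent radical, and let $\ell$ be a nonzero Whittaker functional on $\Pi_1\otimes\Pi_2$. The Jacquet integral
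$$F\longmapsto\int_{U_P}\ell(F(u))\overline{\psi'(u)}\,du$$
continues holomorphically in the inducing parameter and defines a continuous Whittaker functional [Wa, Chapter 15]. On sections supported in $P^-U_P$, compactly modulo $P^-$, the integral converges for every parameter.

Choose such a section with $F(u)=\Phi(u)v$ on $U_P$, where $\Phi\in C_c^\infty(U_P)$, $\int\Phi=1$ and $\ell(v)=1$. A change of variables shows that its Whittaker function satisfies
$$W(t_Z)=\delta(t_Z)^{1/2}\,\omega_1(Z^{-1})\int_{U_P}\Phi(u)\overline{\psi'(t_Zut_Z^{-1})}\,du.$$
The integral tends to $1$ as $Z\to\infty$. Finally, by Dixmier–Malliavin [DM], the smooth vector $W$ is a finite sum $\sum_i\Pi(f_i)W_i$ with $W_i$ smooth and $f_i\in C_c^\infty(B_\infty)$. ∎

### 4.3. Primes dividing the level

We use the following result, [ABN, Theorem 1.6].

> Let $\Pi$ be a generic irreducible representation of $G(\mathbb Q_p)$ with a nonzero $K(p^e)$-fixed vector. There is $c_p\ge0$, depending only on $p$ and $n$ and equal to $0$ for $p>2n$, with the following property. In the Whittaker model for a character of conductor $p^{e+c_p}\mathbb Z_p$, some $K(p^{e+c_p})$-fixed function is nonzero at the identity.

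**Lemma 7.** *Let $p\mid q$. Suppose a $K(q)$-fixed $\psi'$-Whittaker function of $\Pi$ is nonzero at $1$. Then there is such a function $W$ with $W(1)=1$ and $\|W\|^2\ll|q|_p^N$.*

*Proof.* This is the standard argument for Howe vectors. Normalize the given function at $1$, and average it on the right against $\overline{\psi'}$ over $U(\mathbb Z_p)$. The result $W$ is $K(q)$-fixed, has $W(1)=1$, and satisfies $W(gu)=\psi'(u)W(g)$ for $u\in U(\mathbb Z_p)$.

Suppose $W(g)\ne0$ with $g\in\mathrm{GL}_j(\mathbb Q_p)$ and $j<n$. Compare left and right equivariance under the elements of $U(\mathbb Z_p)$ supported in column $j+1$. This shows that the last row of $g$ is congruent to $(0,\dots,0,1)$ modulo $q$. Hence
$$g\in(U\cap\mathrm{GL}_j)\,\mathrm{GL}_{j-1}\,(K(q)\cap\mathrm{GL}_j).$$
By descending induction, $W|_H$ is supported on $U_H(K(q)\cap H)$. There $|W|=1$, and this set has volume $\ll|q|_p^N$ in $U_H\backslash H$. ∎

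## 5. The spectral inequality and Theorem 2

For $\pi\in\mathcal F(q,T)$, define a multiplicative function $A_{\pi,k}$ on the integers prime to $q$ as follows. Its value at $p^l$ is the Schur polynomial of the partition $(l,\dots,l)$ with $k$ parts, evaluated at the Satake parameters of $\pi_p$. In particular $A_{\pi,1}=\lambda_\pi$.

**Proposition 8.** *Let $(m,q)=1$, $Z\ge1$ and $mZ\le Q^{\beta_k}$. Let $f_\infty$ be bounded, measurable and supported in $B_\infty$. For each $\pi$ in a subset $\mathcal S\subset\mathcal F(q,T)$, choose a nonzero $\psi'$-Whittaker function $W_\pi$ of $\pi_\infty$. Then*
$$\sum_{\pi\in\mathcal S}|A_{\pi,k}(m)|^2\,\frac{|(\pi_\infty(f_\infty)W_\pi)(t_Z)|^2}{\delta(t_Z)\|W_\pi\|^2}\ll q^{d+1}Q^\varepsilon\|f_\infty\|_2^2.$$

*Proof.* Keep $\mathcal S$ fixed and replace $q$ by its bounded multiple $q\prod_{p\mid q}p^{c_p}$. Then Lemma 7 applies to every $\pi\in\mathcal S$ at every $p\mid q$.

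Let $W_v'$ be $W_\pi$ at infinity, the function of Lemma 7 at $p\mid q$, and the spherical Whittaker function with $W_p'(1)=1$ elsewhere. Let $\phi_\pi\in\pi$ have Whittaker function $\prod_vW_v'(D_v^{-1}g_v)$.

Let $S$ consist of $\infty$ and the primes dividing $q$. The Rankin–Selberg formula [JS, §4] gives
$$\|\phi_\pi\|^2\asymp\operatorname*{Res}_{s=1}L^S(s,\pi\times\tilde\pi)\prod_{v\in S}\|W_v'(D_v^{-1}\,\cdot)\|^2.$$
The conductor of $\pi$ divides $q^n$ [MY], so its analytic conductor is $\ll Q^n$. By Li's bound [Li], the residue is $\ll Q^\varepsilon$.

Left translation by $D^{-1}$ multiplies the product of the squared norms by
$$\prod_{i<j<n}|D_i/D_j|^{-1}=\delta(D)^{-1}Q^N.$$
With Lemma 7, this gives
$$\|\phi_\pi\|^2\ll Q^\varepsilon\delta(D)^{-1}T^N\|W_\pi\|^2.\tag{5.1}$$

In Section 3, take $x_\infty=1/Z$, $x_p=m$ for $p\nmid q$, and $x_p=1$ for $p\mid q$. Then $M=mZ$. Take $f=f_\infty\otimes\operatorname{vol}(K(q))^{-1}\mathbf 1_{K(q)}$, so that $\|f\|_2^2\le q^{n^2}\|f_\infty\|_2^2$. By (3.1) and Shintani's formula for spherical Whittaker functions,
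$$|\langle\phi_\pi,P\rangle|^2=\frac{\delta(t)}{\delta(t_Z)}\,|A_{\pi,k}(m)|^2\,|(\pi_\infty(f_\infty)W_\pi)(t_Z)|^2.$$
The $\phi_\pi$ are mutually orthogonal. Bessel's inequality and Proposition 4 give
$$\sum_{\pi\in\mathcal S}\frac{|\langle\phi_\pi,P\rangle|^2}{\|\phi_\pi\|^2}\ll\delta(t)\delta(D)Q^{-N}q^{n^2}\|f_\infty\|_2^2.$$
Insert (5.1) and use $n^2-N=d+1$. ∎

*Proof of Theorem 2.* Take $Z=1$ and $f_\infty=\operatorname{vol}(B_\infty)^{-1}\mathbf 1_{B_\infty}$, and take $W_\pi$ from Lemma 5. Then $\|f_\infty\|_2^2\ll T^{n^2-1}$, so
$$\sum_{\pi\in\mathcal F(q,T)}|A_{\pi,k}(m)|^2\ll qQ^{d+\varepsilon}\qquad\big((m,q)=1,\ m\le Q^{\beta_k}\big).\tag{5.2}$$
The case $k=1$ is (1.2). The case $m=1$ gives, for every $n\ge2$,
$$\#\mathcal F(q,T)\ll qQ^{d+\varepsilon}.\tag{5.3}$$

For the density bounds we extend the recurrence argument of [Bl]. Order the Satake parameters of $\pi_p$ so that $|\alpha_i|=p^{\sigma_i}$. We have $|\sigma_i|<1/2$ by [JS]. Write $\alpha_I=\prod_{i\in I}\alpha_i$, $I_0=\{1,\dots,k\}$ and $u_l=A_{\pi,k}(p^l)$. For distinct $\alpha_i$, Weyl's character formula gives
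$$u_l=\sum_{|I|=k}\alpha_I^l\prod_{i\in I,\,j\notin I}(1-\alpha_j/\alpha_i)^{-1}.$$
Let $\mathsf S$ be the shift $u_l\mapsto u_{l+1}$. Then
$$\prod_{I\ne I_0}(\mathsf S-\alpha_I)\,u_l=\alpha_{I_0}^l\,\frac{\prod_{I\ne I_0}(\alpha_{I_0}-\alpha_I)}{\prod_{i\le k<j}(1-\alpha_j/\alpha_i)},$$
and this identity extends by continuity to coinciding parameters.

For $k=1$ the right side is $\alpha_1^{l+n-1}$. For general $k$, it has modulus $\gg_{p,\varepsilon}p^{ls_k}$ provided $\sigma_k-\sigma_{k+1}\ge\varepsilon$. In either case,
$$p^{2ls_k}\ll_{p,\varepsilon}\sum_{0\le j<\binom nk}|u_{l+j}|^2.$$
Take $l\ge0$ maximal with $p^{l+\binom nk}\le Q^{\beta_k}$. If there is no such $l$, then $Q\ll_p1$ and (5.3) suffices. By (5.2),
$$\sum_\pi Q^{2\beta_ks_k(\pi_p)}\ll_{p,\varepsilon}qQ^{d+\varepsilon},$$
where for $k\ge2$ the sum is restricted to $\sigma_k-\sigma_{k+1}\ge\varepsilon$.

The case $k=1$ gives (1.3). For $\theta\ge\varepsilon$, summing over $k$ and applying Lemma 3 gives (1.4). For $\theta<\varepsilon$, use (5.3) and adjust $\varepsilon$. ∎

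## 6. Dimensions of fixed spaces

Bounds of the following kind are due to Lapid [La] and to Dalal, Gerbelli-Gauthier and Marshall [DGM]. We include proofs because we need constants independent of $p$.

**Lemma 9.** *If $\Pi$ is an irreducible smooth representation of $G(\mathbb Q_p)$ and $e\ge1$, then $\dim\Pi^{K(p^e)}\ll_ne^np^{eN}$.*

*Proof.* Induction from a parabolic $P$ multiplies the dimension of the fixed space by
$$|P(\mathbb Z/p^e)\backslash G(\mathbb Z/p^e)|\ll p^{e\dim(G/P)}.$$
So we may assume that $\Pi$ is supercuspidal and $n\ge2$.

Use a character of conductor $p^e\mathbb Z_p$, and let $W$ be a $K(p^e)$-fixed Whittaker function. It is determined by $W|_H$, which has compact support modulo $U_H$. By equivariance, this support lies in the sets
$$U_H\operatorname{diag}(p^{l_1},\dots,p^{l_{n-1}})H(\mathbb Z_p),\qquad l_1\ge\dots\ge l_{n-1}\ge0.\tag{6.1}$$
The same holds for $\widetilde W(g)=W(w_0\,{}^tg^{-1})$, where $w_0$ is the long Weyl element.

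Let $W'$ be a Whittaker function, for the inverse character, of a generic irreducible representation of $H(\mathbb Q_p)$. By (6.1), the integral $\Psi(s,W,W')=\int_{U_H\backslash H}WW'|\det|^{s-1/2}$ is a polynomial in $p^{-s}$. Likewise $\Psi(1-s,\widetilde W,\widetilde W')$ is a polynomial in $p^s$. The local $L$-factors are $1$, so the functional equation [JPS2] reads
$$\Psi(1-s,\widetilde W,\widetilde W')=c\,p^{(n(n-1)e-f)s}\,\Psi(s,W,W'),$$
where $c\ne0$ and $f\ge0$ is the conductor exponent of the pair. Hence $\Psi(s,W,W')$ has degree at most $n(n-1)e$.

A compactly supported function orthogonal to all $W'$ is zero [JPS1, §3]. So $W$ vanishes on (6.1) unless $\sum l_i\le n(n-1)e$. This leaves $O(e^{n-1})$ sets. Each contains at most $|U_H(\mathbb Z/p^e)\backslash H(\mathbb Z/p^e)|\le p^{eN}$ double cosets for $U_H$ and $K(p^e)\cap H$. ∎

**Lemma 10.** *Let $\rho$ be a generic irreducible unitary representation of $\mathrm{GL}_2(\mathbb Q_p)$. Let $\Pi$ be the Langlands quotient of $\rho|\det|^{1/2}\times\rho|\det|^{-1/2}$. Then, for $e\ge1$,*
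$$\dim\Pi^{K(p^e)}\le(2e+1)\,p^{3e}\dim\rho^{K(p^e)}.$$

*Proof.* The representation $\Pi$ is unitary and infinite-dimensional. Its highest Bernstein–Zelevinsky derivative is the second, and is an unramified twist of $\rho$ ([Ta] and [Ze, Theorem 8.1]).

Let $R\cong\mathbb Q_p^3$ be the subgroup of $U(\mathbb Q_p)$ supported in the last column. Vectors of $\Pi$ are compactly supported sections of a sheaf on $\widehat R\cong\mathbb Q_p^3$, whose stalks are the twisted Jacquet modules [BZ]. By the statement on derivatives, the stalk at $(0,0,1)$ is an unramified twist of $\rho$ as a $\mathrm{GL}_2$-module.

A $K(p^e)$-fixed vector is supported in $p^{-e}\mathbb Z_p^3$. Suppose it is supported in $p^{e+1}\mathbb Z_p^3$. Then it is fixed by $(1+p^{-e-1}E_{14})(1+p^eE_{41})$. This element has non-integral trace, so it generates an unbounded subgroup of $\mathrm{SL}_4(\mathbb Q_p)$. By the Howe–Moore theorem, the vector is zero.

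A fixed vector is therefore determined by its values on the $2e+1$ shells in $p^{-e}\mathbb Z_p^3\setminus p^{e+1}\mathbb Z_p^3$. Each shell has at most $p^{3e}$ orbits under $K(p^e)\cap\mathrm{GL}_3$. Each point can be moved to $(0,0,1)$ by an element of $\mathbb Q_p^\times\mathrm{GL}_3(\mathbb Z_p)$, which normalizes that group. So the value at each point lies in a space of dimension at most $\dim\rho^{K(p^e)}$. ∎

## 7. Proof of Theorem 1

By strong approximation, $G(\mathbb Q)\backslash G(\mathbb A)^1/K(q)$ consists of $\varphi(q)$ copies of $\Gamma(q)\backslash\mathrm{SL}_n(\mathbb R)$. The discrete spectrum of $G$ has multiplicity one [MW]. Hence
$$\varphi(q)\,m(\tau,\Gamma(q))=\sum_{\pi:\ \tau\subset\pi_\infty}\dim\pi_{\mathrm{fin}}^{K(q)},\tag{7.1}$$
where $\pi$ runs over the discrete spectrum.

The group $\mathrm{SL}_n(\mathbb R)$ has index two in $G(\mathbb R)/\mathbb R_{>0}$. So there are at most two choices for $\pi_\infty$, and each contains $\tau$ once. Fix one of them, $\Pi$, and put $\theta=\theta(\Pi)$. Fix $T$ large in terms of $\Pi$.

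Let $\mu$ denote the contribution to $m(\tau,\Gamma(q))$ of a given part of the spectrum with $\pi_\infty\cong\Pi$. By (1.1), it suffices to prove for each part that
$$\mu\ll_\Pi q^{(n^2-1)(1-\theta)+\varepsilon}.\tag{7.2}$$

### The cuspidal spectrum

Let $\mathcal S$ be the set of $\pi\in\mathcal F(q,T)$ with $\pi_\infty\cong\Pi$. We may assume that $\Pi$ is generic. We claim that
$$\#\mathcal S\ll_\Pi q^{d+1-(n^2-1)\theta+\varepsilon}.$$
If $\theta=0$ or $q$ is bounded, this follows from (5.3).

Otherwise choose $k$ by Lemma 3, and put $Z=q^{\beta_k}$. Lemma 6 supplies a pair $(f_i,W_i)$ from a finite list independent of $q$. Apply Proposition 8 with $m=1$, with $f_\infty=f_i$, and with $W_\pi=W_i$ for every $\pi\in\mathcal S$. This gives
$$\#\mathcal S\cdot q^{2\beta_ks_k}\ll_\Pi q^{d+1+\varepsilon},$$
and the claim follows from Lemma 3.

By Lemma 9, each term of (7.1) is $\ll q^{N+\varepsilon}$. Since $d+N=n^2-1$, we obtain (7.2).

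### The residual spectrum

By Mœglin–Waldspurger [MW], a residual $\pi$ is the Langlands quotient of
$$\rho|\det|^{(b-1)/2}\times\dots\times\rho|\det|^{(1-b)/2},$$
where $n=rb$, $b\ge2$, and $\rho$ is cuspidal on $\mathrm{GL}_r$. If $r=1$, then $\tau$ is trivial and has multiplicity one.

Let $r\ge2$. If $\pi$ contributes, then $\rho$ has a $K(q)$-fixed vector, and its infinitesimal character is bounded in terms of $\Pi$. Apply (5.3) for $\mathrm{GL}_r$ and Lemma 9 for $\mathrm{GL}_n$. This gives $\mu\ll q^{d_r+N+\varepsilon}$. So (7.2) holds whenever
$$(n^2-1)\theta\le d_n-d_r.\tag{7.3}$$

The exponents of $\Pi$ are the numbers $\sigma_i(\rho_\infty)+(b+1)/2-j$, for $1\le i\le r$ and $1\le j\le b$, and $|\sigma_i(\rho_\infty)|<1/2$. Let $k\le n/2$, and let $i\in\{0,\dots,r-1\}$ be the residue of $k$ modulo $r$. Summing the $k$ largest exponents gives
$$s_k(\Pi)=\frac{k(n-k)}{2r}-\frac{i(r-i)}{2r}+s_i(\rho_\infty).\tag{7.4}$$
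Put $\iota=\min(i,r-i)$. Then $s_i(\rho_\infty)\le\iota/2$, so the last two terms of (7.4) sum to at most $\iota^2/(2r)$. Also $k(n-k)\ge\iota(n-\iota)$. Therefore
$$\theta\le\frac1r\cdot\frac n{n-\lfloor r/2\rfloor}.$$

There are four cases.

- **$r\ge4$.** Then $\theta\le1/3$, while $d_n-d_r\ge(n^2-r^2)/2\ge3n^2/8$. So (7.3) holds.
- **$r=3$.** Since $n\ge6$, we have $(n^2-1)\theta\le n(n+1)/3\le n(n+1)/2-6$. This is (7.3).
- **$r=2$, $n\ge6$.** Selberg's bound $\sigma_1(\rho_\infty)\le1/4$ and (7.4) give $\theta\le1/2$. Since $(n^2-1)/2\le n(n+1)/2-3$, (7.3) holds.
- **$r=2$, $n=4$.** Again $\theta\le1/2$. Lemmas 9 and 10 give $\dim\pi_{\mathrm{fin}}^{K(q)}\ll q^{4+\varepsilon}$. Hence $\mu\ll q^{6+\varepsilon}$, and (7.2) holds because $6\le15/2$.

This proves (a).

### Cocompact lattices

We transfer the bound as in [ABN]. Formula (7.1) also holds for $\Gamma_{\mathcal O}(q)$. The sum is then over automorphic representations $\pi'$ of the multiplicative group of the algebra, with level $\mathcal O_p^\times$ at the ramified primes. At those primes the fixed spaces have dimension at most one.

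By [Bad, Theorem 5.1], the $\pi'$ occur with multiplicity one. The Jacquet–Langlands map $\pi'\mapsto\pi$ injects them into the discrete spectrum of $G$, and it preserves the local components at split places.

Let $p$ be ramified. The representations $\pi'_p$ with an $\mathcal O_p^\times$-fixed vector lie in finitely many Bernstein components. The local correspondence is defined on standard modules through the bijection of discrete series, which commutes with unramified twists. So the corresponding $\pi_p$ also lie in finitely many Bernstein components.

Hence there is an integer $q_0=q_0(\mathcal O)$, supported on the ramified primes, such that each of these $\pi_p$ has a nonzero $K(q_0)$-fixed vector. Comparing the two versions of (7.1) gives
$$m(\tau,\Gamma_{\mathcal O}(q))\le\varphi(q_0)\,m(\tau,\Gamma(qq_0)).$$
Part (b) now follows from (a). ∎

## References

- [AB] E. Assing, V. Blomer, *The density conjecture for principal congruence subgroups*, Duke Math. J. 173 (2024).
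- [ABN] E. Assing, V. Blomer, P. D. Nelson, *Local analysis of the Kuznetsov formula and the density conjecture*, arXiv:2404.05561.
- [AJ] E. Assing, S. Jana, *On the spectral aspect density hypothesis and application*, arXiv:2504.12150.
- [Bad] A. I. Badulescu, *Global Jacquet–Langlands correspondence, multiplicity one and classification of automorphic representations*, Invent. Math. 172 (2008).
- [Bar] E. M. Baruch, *A proof of Kirillov's conjecture*, Ann. of Math. 158 (2003).
- [BZ] I. N. Bernstein, A. V. Zelevinsky, *Representations of the group GL(n,F) where F is a non-archimedean local field*, Russian Math. Surveys 31 (1976).
- [Bl] V. Blomer, *Density theorems for GL(n)*, Invent. Math. 232 (2023).
- [Bu] J. Buttcane, *The arithmetic Kuznetsov formula on GL(3), II: The general case*, arXiv preprint (2019).
- [CPS] J. W. Cogdell, I. Piatetski-Shapiro, *The Arithmetic and Spectral Analysis of Poincaré Series*, Academic Press, 1990.
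- [DGM] R. Dalal, M. Gerbelli-Gauthier, S. Marshall, *Uniform bounds and uncertainty for asymptotics of representations of p-adic GL_N*, arXiv:2511.11063.
- [DM] J. Dixmier, P. Malliavin, *Factorisations de fonctions et de vecteurs indéfiniment différentiables*, Bull. Sci. Math. 102 (1978).
- [GK] K. Golubev, A. Kamber, *On Sarnak's density conjecture and its applications*, arXiv:2004.00373.
- [Hu] M. N. Huxley, *Exceptional eigenvalues and congruence subgroups*, Contemp. Math. 53 (1986).
- [Ja] H. Jacquet, *Distinction by the quasi-split unitary group*, Israel J. Math. 178 (2010).
- [JPS1] H. Jacquet, I. Piatetski-Shapiro, J. Shalika, *Conducteur des représentations du groupe linéaire*, Math. Ann. 256 (1981).
- [JPS2] H. Jacquet, I. Piatetski-Shapiro, J. Shalika, *Rankin–Selberg convolutions*, Amer. J. Math. 105 (1983).
- [JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic representations I*, Amer. J. Math. 103 (1981).
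- [Ko] B. Kostant, *On Whittaker vectors and representation theory*, Invent. Math. 48 (1978).
- [La] E. Lapid, *On the support of matrix coefficients of supercuspidal representations of the general linear group over a local non-archimedean field*, arXiv:1802.07154.
- [Li] Xiannan Li, *Upper bounds on L-functions at the edge of the critical strip*, IMRN (2010).
- [LP] J. D. Lichtman, A. Pascadi, *Density theorems for GL_n via Rankin–Selberg L-functions*, arXiv:2408.13682.
- [Lu] C. Lutsko, *Spherical density for real semisimple groups*, arXiv:2610.00298.
- [MY] M. Miyauchi, T. Yamauchi, *A remark on conductor, depth and principal congruence subgroups*, J. Algebra 592 (2022).
- [MW] C. Mœglin, J.-L. Waldspurger, *Le spectre résiduel de GL(n)*, Ann. Sci. ÉNS 22 (1989).
- [Ne] P. D. Nelson, *Bounds for standard L-functions*, arXiv:2109.15230.
- [Sa] P. Sarnak, *Diophantine problems and linear groups*, Proc. ICM Kyoto (1990).
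- [SX] P. Sarnak, X. Xue, *Bounds for multiplicities of automorphic representations*, Duke Math. J. 64 (1991).
- [Ta] M. Tadić, *Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case)*, Ann. Sci. ÉNS 19 (1986).
- [Vo] D. A. Vogan, *Gelfand–Kirillov dimension for Harish-Chandra modules*, Invent. Math. 48 (1978).
- [Wa] N. R. Wallach, *Real Reductive Groups II*, Academic Press, 1992.
- [Ze] A. V. Zelevinsky, *Induced representations of reductive p-adic groups II*, Ann. Sci. ÉNS 13 (1980).
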